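\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newcommand{\poly}{\operatorname{poly}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\HH}{\mathcal{H}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}

\begin{document}

\title{Pachner Moves and Vertex Spheres:\\ A Polynomial Bound for Triangulations of the 3--Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every triangulation of the 3--sphere can be transformed into the boundary of the 4--simplex by a number of Pachner moves that is polynomial in the number of tetrahedra. The previous bounds were exponential in the square of this number. The method also converts a triangulation of any closed, orientable, irreducible 3--manifold, with three exceptions, into a 0--efficient one by polynomially many moves.
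\end{abstract}

\noindent\textbf{MSC:} 57Q15, 57K30.\\
\textbf{Keywords:} 3--manifold, triangulation, Pachner move, normal surface, Brouwer homeomorphism.

\section{Introduction}

Segerman and Tillmann \cite{st} show that a solution to Thurston's gluing equations forces every edge of a triangulation to be essential. Solvability is therefore a property of the triangulation and not only of the manifold. In the 3--sphere, for instance, the double of a tetrahedron carries a curve of solutions, whereas no one-vertex triangulation carries any. Luo's programme \cite{luo} for studying closed manifolds through these equations begins by exchanging the given triangulation for an efficient one. Any two triangulations of a closed 3--manifold are related by Pachner moves \cite{pachner}, so one would like to know how far a bad triangulation can be from a good one. The 3--sphere is the basic case of this question, since any triangulated ball can be hidden inside any manifold.

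King \cite{king} and Mijatovi\'c \cite{mij} used the recognition algorithm of Rubinstein \cite{rub} and Thompson \cite{tho} to simplify a triangulation of $S^3$ with $n$ tetrahedra by $2^{O(n^2)}$ moves. Burton's computations \cite{burton} suggest that far fewer are needed. Sphere recognition lies in NP by work of Schleimer \cite{sch} and Ivanov \cite{iva}, and in coNP by work of Baldwin and Sivek \cite{bs}, but the certificates are not sequences of moves. More recently, Lackenby \cite{lack1,lack2} obtained polynomial bounds for Reidemeister moves on link diagrams, and Tillmann and Tsvietkova \cite{tt} showed that moving between triangulations is NP--hard. To our knowledge, no subexponential bound on Pachner moves was known for $S^3$. Our main result is a polynomial one. Definitions are given in Sections~\ref{sec:moves} and~\ref{sec:sphere}.

\begin{thm}\label{thm:main}
There is a polynomial $p$ such that every triangulation of $S^3$ with $n$ tetrahedra can be transformed into the boundary of the 4--simplex by at most $p(n)$ Pachner moves.
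\end{thm}

\begin{cor}\label{cor:simplicial}
Every simplicial 3--sphere can be transformed into the boundary of the 4--simplex by polynomially many Pachner moves in such a way that all intermediate triangulations are simplicial complexes.
\end{cor}

A triangulation is \emph{0--efficient} if its only normal spheres are vertex links. Jaco and Rubinstein \cite{jr} produce such triangulations by crushing normal spheres. This global operation can be replaced by polynomially many local ones.

\begin{thm}\label{thm:efficient}
There is a polynomial $p$ with the following property. Let $M$ be a closed, orientable, irreducible 3--manifold other than $S^3$, $\RP^3$ and $L(3,1)$. Then every triangulation of $M$ with $n$ tetrahedra is within $p(n)$ Pachner moves of a 0--efficient triangulation with at most $n$ tetrahedra.
\end{thm}

The obstacle to both theorems is that the spheres one needs to crush are only known to consist of at most exponentially many discs. One cannot afford to subdivide the triangulation along them. The following result avoids this.

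\begin{thm}\label{thm:boxes}
Let $T$ be a triangulation with $n$ tetrahedra of a closed, orientable, irreducible 3--manifold other than $\RP^3$, and let $\Sigma$ be a vertex sphere in $T$. Then $T$ is within polynomially many Pachner moves of a triangulation that contains $\Sigma$ as a subcomplex. The latter can be chosen to contain also every piece of $T$ cut along $\Sigma$ that does not lie between two parallel discs.
\end{thm}

The discs of $\Sigma$ are arranged in stacks. We group together adjacent discs that lie at least $t$ sheets away from the ends of their stacks, and then repeatedly halve $t$. There are only $O(n)$ rounds. They are cheap provided that the groups are discs and do not spiral many times through a stack. The first property follows from the extremality of $\Sigma$. The second, Proposition~\ref{pro:spiral}, is the main new ingredient, and it is deduced from Brouwer's theory of fixed point free homeomorphisms of the plane.

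Several ideas are borrowed. Induction by cutting along spheres is due to Casson and to Jaco and Rubinstein \cite{jr}, and we use it in the language of Matveev's spines \cite{mat}. Exchanging discs in vertex surfaces goes back to Jaco and Tollefson \cite{jt}. The halving procedure is a relative of Rauzy induction and of the orbit-counting algorithm of Agol, Hass and Thurston \cite{aht}. The principle that an extremal surface cannot have large periodic parts appears, for arc presentations, in \cite{lack1}.

\medskip
\noindent\textbf{Outline:} Section~\ref{sec:moves} collects operations that cost polynomially many moves. Section~\ref{sec:sphere} studies vertex spheres and bounds their spirals. The box construction and the proofs of the main results are in Section~\ref{sec:boxes}. Section~\ref{sec:examples} contains two examples.

\section{Triangulations, partitions and spines}\label{sec:moves}

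\subsection{Triangulations and moves}

Throughout, $M$ is a closed, orientable, irreducible 3--manifold other than $\RP^3$. Thus every sphere in $M$ separates, and $M$ contains no projective plane. We work in the PL category. The notation $\poly(m)$ stands for a quantity bounded by a universal polynomial in $m$.

A \emph{triangulation} is a finite set of tetrahedra whose faces are glued in pairs by affine maps; self-identifications are allowed. A \emph{Pachner move} is a 1--4 move, a 2--3 move or the inverse of one of these, applied to distinct tetrahedra. The least number of moves relating $T$ to a triangulation isomorphic to $T'$ is denoted $d(T,T')$.

Starring a triangle between distinct tetrahedra takes two moves. Starring an edge surrounded by $k\ge2$ distinct tetrahedra takes one 1--4 move, $k-2$ moves of type 2--3 and one 3--2 move. Together with the relative version of Alexander's theorem \cite[Theorem 3.2.B]{tv}, this gives:
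\begin{itemize}
\item[(R)] Two simplicial triangulations of a compact 3--manifold that agree on the boundary are related by Pachner moves that do not change the boundary.
\end{itemize}
We apply (R) only to finitely many fixed configurations.

Let $w$ be a vertex whose tetrahedra each have four distinct vertices, and let $D$ be a disc made up of triangles in the link of $w$. \emph{Splitting $w$ along $D$} replaces the cone $w*D$ by $w'*(D\cup w*\partial D)$, where $w'$ is a new vertex. This takes one move for each triangle of $D$. Indeed, choose a shelling of $D$. The first triangle gives a 1--4 move, a triangle attached along one edge gives a 2--3 move, and a triangle attached along two edges gives a 3--2 move. These moves preserve simplicial complexes.

\subsection{Partitions}

Suppose $M$ is obtained from finitely many disjoint 3--balls by triangulating their boundaries and gluing the triangles in pairs. The image $K\subset M$ of the boundaries, regarded as a polyhedron, is termed a \emph{partition}. Any triangulation of $K$ pulls back to the boundaries of the balls, and coning gives a triangulation $c(K)$ of $M$. The \emph{size} of a triangulation of $K$ is its number of triangles. For example, the 2--skeleton $T^{(2)}$ of a triangulation $T$ is a partition, and $c(T^{(2)})$ is obtained from $T$ by a 1--4 move on each tetrahedron.

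\begin{lem}\label{lem:partition}
Let $K$ be a partition.
\begin{enumerate}
\item[(a)] The cones on any two triangulations of $K$ of size at most $m$ are within $\poly(m)$ moves.
\item[(b)] Let $K'=K\cup\Delta$, where $\Delta$ is a properly embedded disc in one of the balls. If $K'$ has a triangulation of size $m$ with $K$ as a subcomplex, then $d(c(K),c(K'))\le\poly(m)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The points at which $K$ is not a surface form a graph, which is a subcomplex of every triangulation. Cutting along it gives the \emph{regions} of $K$. These are two-sided, since otherwise a M\"obius band and a disc in an adjacent ball would form a projective plane. Hence each region lies in the boundary of a ball and is planar.

Starring a triangle of $K$, or flipping an edge between two distinct triangles inside a region, changes $c(K)$ by two moves. Once all triangles are starred, the tetrahedra around each old edge are distinct, so such an edge can be subdivided. We may therefore arrange that the two triangulations agree on the singular graph, up to isotopy, and have the same number of vertices inside each region.

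Now consider one region. If it is a sphere, first cut it along an edge with distinct ends. A prescribed boundary vertex can be joined to a prescribed interior vertex, or to a prescribed vertex on another boundary component, by an arc that crosses each triangle at most once. Flips turn this arc into an edge. Cut along it and repeat, making the same prescriptions in both triangulations. We end with a polygon without interior vertices, which we flip to a fan. This takes $\poly(m)$ flips, and the two results differ by a homeomorphism of the region fixing its boundary. That homeomorphism lifts to the boundaries of the balls and extends by coning, so the resulting cones are isomorphic.

(b) By (a), we may assume that the boundary of the ball is simplicial and that $\Delta$ is the cone on $\partial\Delta$. The curve $\partial\Delta$ cuts the boundary of the ball into two discs. Splitting the cone point along one of them and then along the other turns $c(K)$ into $c(K')$.
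\end{proof}

Part (a) is used for its freedom as much as for its bound: the triangulation of a partition may be chosen afresh at each step, and no track need be kept of how the choices intersect. It also shows that barycentric subdivision costs polynomially many moves. We refer to the passage from $K'$ to $K$ in (b) as \emph{merging} two balls.

\subsection{Spines and handles}

A \emph{spine} is a cell complex $P\subset M$ of dimension at most two such that the complement of a regular neighbourhood of $P$ is a union of balls. Its \emph{size} is the number of simplices in its barycentric subdivision. Thicken the cells of $P$ to handles. The boundaries of these handles form a partition $H(P)$, whose size is linear in that of $P$. To \emph{puncture} $P$ is to delete an open 2--cell that has different complementary balls on its two sides.

\begin{lem}\label{lem:spine}
Let $P$ be a spine of size $m$.
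\begin{enumerate}
\item[(a)] If $P'$ is obtained from $P$ by punctures and elementary collapses, then $c(H(P))$ and $c(H(P'))$ are within $\poly(m)$ moves.
\item[(b)] If $P$ is the 2--skeleton of a cell decomposition of $M$, and $P^*$ is the dual 2--skeleton, then $H(P)=H(P^*)$, and $c(H(P))$ is within $\poly(m)$ moves of $c(P)$.
\end{enumerate}
\end{lem}

\begin{proof}
A puncture merges a 2--handle with the two adjacent balls. An elementary collapse merges first the handle of the free face, and then the handle of the collapsed cell, with the adjacent ball. This gives (a).

In (b), both $H(P)$ and $H(P^*)$ are the 2--skeleton of the complex dual to the barycentric subdivision. For suitable triangulations, $c(P)$ is the first barycentric subdivision and $c(H(P))$ is the second.
\end{proof}

From now on, distances between partitions and spines refer to these associated triangulations. One case of Lemma~\ref{lem:spine} will be used repeatedly. Suppose a ball of a partition has the form $D\times I$ and is subdivided by walls $G\times I$, where $G$ is a graph that cuts the disc $D$ into discs. Then the walls can be removed by punctures and collapses. One punctures the walls dual to a maximal tree of the dual graph, and collapses the rest.

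\subsection{Connected sums}

Let $Q$ be the triangulation of $\partial\Delta^3\times I$ obtained by starring its six squares and then its four prisms. A \emph{sum} $S\#T$ of two triangulations is formed by removing an open tetrahedron from each and inserting $Q$ between them. For a triangulation $T$ of $S^3$, define
\[
\kappa(T)=\sup d(S\#T,S),
\]
where the supremum is over all triangulations $S$ of closed 3--manifolds and all such sums.

\begin{lem}\label{lem:kappa}
There is a constant $C$ such that, for all triangulations of $S^3$,
\begin{gather*}
\kappa(T)\le\kappa(T')+C\,d(T,T'),\qquad
\kappa(T_1\#T_2)\le\kappa(T_1)+\kappa(T_2)+C,\\
\kappa(\partial\Delta^4)\le C,\qquad
d(T,\partial\Delta^4)\le\kappa(T)+C.
\end{gather*}
\end{lem}

\begin{proof}
A move on $T$ that avoids the removed tetrahedron can be made in $S\#T$. A move that involves it is imitated by boundedly many moves, by (R). This proves the first inequality.

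If $S$ is attached to $T_1\#T_2$ at a tetrahedron of $T_1$, then the sum is $(S\#T_1)\#T_2$, and we remove first $T_2$ and then $T_1$. The case of $T_2$ is symmetric. If $S$ is attached inside $Q$, then by (R) a bounded number of moves leads to the first case, with $T_1$ changed by a 1--4 move.

The third inequality is an instance of (R). For the last, compare both $T$ and $\partial\Delta^4$ with $\partial\Delta^4\#T$.
\end{proof}

Suppose the partition $K$ contains a sphere $\Sigma$, with sides $A$ and $B$. Then $K_A=K\cap\overline A$ is a partition of the manifold obtained by capping off $A$ with one ball, and similarly for $K_B$. We say that $K$ is \emph{cut} into $K_A$ and $K_B$.

\begin{lem}\label{lem:cut}
Suppose that $K$ has a triangulation of size $m$ with $\Sigma$ as a subcomplex. If $M=S^3$, then
\[
\kappa(K)\le\kappa(K_A)+\kappa(K_B)+\poly(m).
\]
In general, if $B$ is a ball, then $d(K,K_A)\le\kappa(K_B)+\poly(m)$.
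\end{lem}

\begin{proof}
We may assume that $K$ is simplicial, so that each tetrahedron of $c(K)$ has distinct vertices. Split the vertices of $\Sigma$ one after another along the parts of their links that lie in $B$. This inserts a collar $\Sigma\times I$ between $A$ and $B$, in which each prism consists of three tetrahedra. Regard the 2--skeleton as a partition and merge the tetrahedra of each prism. The collar is now subdivided by the walls $\Sigma^{(1)}\times I$.

The graph $\Sigma^{(1)}$ contains a wheel, and hence a subdivided complete graph on four vertices. Remove the walls over all other edges, and add the spheres $\Sigma\times\{1/3,2/3\}$ one disc at a time. Triangulate the resulting partition so that the middle slab becomes $Q$. We obtain a sum $T_A\#T_B$. Removing the remaining walls and the extra sphere on each side shows that $T_A$ and $T_B$ are within $\poly(m)$ moves of $K_A$ and $K_B$. Now apply Lemma~\ref{lem:kappa}.
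\end{proof}

\section{The vertex sphere and its shifts}\label{sec:sphere}

\subsection{Vertex spheres}

Let $T$ be a triangulation of $M$ with $n$ tetrahedra. In each tetrahedron allow the four types of normal triangle, and at most one type of normal quadrilateral or octagon. The non-negative solutions of the matching equations form a rational polyhedral cone. Its integer points correspond to embedded surfaces up to normal isotopy, and the Euler characteristic is a linear function on it. A \emph{vertex sphere} is a sphere that lies on an extreme ray of such a cone and is not a vertex link. It contains a quadrilateral or an octagon. We do not restrict the number of octagons.

We use the following theorem of Rubinstein and Thompson \cite{rub,tho}, in the form given in \cite[Section 5]{jr}: \emph{a 0--efficient triangulation of $S^3$ contains a sphere made up of one octagon together with normal triangles and quadrilaterals.}

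\begin{lem}\label{lem:exists}
If $T$ is not 0--efficient, or if $M=S^3$, then $T$ contains a vertex sphere. Every vertex sphere consists of at most $2^{O(n)}$ discs.
\end{lem}

\begin{proof}
In both cases some cone contains a sphere $\Sigma_0$ that is not a vertex link. At each vertex of $T$, some triangle type is absent from $\Sigma_0$, since otherwise the link of that vertex would be a component. Write $\Sigma_0$ as a positive combination of primitive integer points on extreme rays. These are connected surfaces, none is a vertex link, and one has positive Euler characteristic. As $M$ contains no projective plane, that one is a sphere. The bound follows from Cramer's rule and Hadamard's inequality, as in \cite{hlp}.
\end{proof}

For the rest of this section, fix a vertex sphere $\Sigma$ with sides $A$ and $B$, and let $W$ be its number of discs.

\subsection{Shifts}

The sphere cuts the tetrahedra into pieces. A piece between two consecutive discs of the same type is a \emph{prism}. Every other piece is a \emph{block}. There are at most $6n$ blocks, each with boundedly many faces. The discs give $\Sigma$ a cell structure, whose barycentric subdivision is denoted $\Sigma'$. Fibre the prisms by intervals, compatibly on common faces, so that passing from one end of a prism to the other is simplicial for $\Sigma'$.

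Let $U_A$ be the interior in $\Sigma$ of the union of those closed discs that bound a prism in $A$. Following fibres through $A$ gives an involution $\sigma_A$ of $U_A$, which reverses the orientation of $\Sigma$. Define $U_B$ and $\sigma_B$ in the same way. A cell of $\Sigma$ is \emph{critical} if it does not lie in $U_A\cap U_B$. Every critical cell lies in the boundary of a block, so there are $O(n)$ of them.

For $x\in\Sigma$ put
\[
x+1=\sigma_Ax,\quad x+2=\sigma_B\sigma_Ax,\ \dots,\qquad
x-1=\sigma_Bx,\quad x-2=\sigma_A\sigma_Bx,\ \dots,
\]
for as long as these are defined. The sequence $\dots,x-1,x,x+1,\dots$ is the \emph{column} of $x$. It runs monotonically through a stack of parallel cells. A \emph{window} is a set of consecutive terms of a column. The partially defined map
\[
s(x)=x+2
\]
is injective, simplicial and orientation preserving, and it has no periodic points.

Let $\Omega(a,b)$ be the set of those $x$ for which $x+i$ is defined whenever $-a\le i\le b$, and put $\Omega_t=\Omega(t,t)$. These sets are open, and they are unions of open cells. If $x\in\Omega_t$ and $|i|\le t$, then $x+i\in\Omega_{t-|i|}$.

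\begin{lem}\label{lem:shallow}
The barycentres of the simplices of $\Sigma'$ that have a vertex outside $\Omega_t$ are contained in $O(n^2)$ windows of length at most $2t+1$.
\end{lem}

\begin{proof}
If the vertex $w$ is not in $\Omega_t$, then $w+i$ lies in a critical cell for some $|i|<t$. The shift by $i$ is defined on the open star of $w$, and carries the simplices at $w$ to those at $w+i$. Critical cells contain $O(n)$ vertices of $\Sigma'$, and each of these lies in $O(n)$ simplices.
\end{proof}

\subsection{Deep regions are discs}

Apart from the bound on $W$, the extremality of $\Sigma$ is used only in the next lemma. We measure area on $\Sigma$ so that each disc has area one and the shifts preserve area.

\begin{lem}\label{lem:fins}
Every component $V$ of $U_A$ is an open disc of area less than $W/2$, and is disjoint from $\sigma_AV$. The same holds for $U_B$.
\end{lem}

\begin{proof}
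Suppose that $\sigma_AV=V$. Then $V/\sigma_A$ is non-orientable. The fibres over a one-sided curve in it form a M\"obius band with boundary on $\Sigma$, and adding a disc of $\Sigma$ gives a projective plane. This is impossible, so $V$ and $\sigma_AV$ are disjoint. In particular $U_A\ne\Sigma$, so $A$ contains a block and $V$ has area less than $W/2$. The same argument applies to $B$.

Let $\gamma\subset V$ be a simple closed curve in general position, and put $\gamma'=\sigma_A\gamma$. These curves bound disjoint discs $D,D'\subset\Sigma$. Let $F\subset\overline A$ be the annulus of fibres between them. The sphere $D\cup F\cup D'$ separates $M$. One side contains $B$ and $\Sigma\setminus(D\cup D')$. Call the other side $A_0\subset A$.

Let $N$ be the union of the prisms and a thin product neighbourhood of $\Sigma$. It is fibred by intervals, and every closed surface in $N$ transverse to the fibres is made up of discs of the types that occur in $\Sigma$. Form such a surface $\Sigma_1$ by deleting $D$ from $\Sigma$ and inserting a copy of $D'$ pushed slightly into $A_0$, joined to $\gamma$ by a ramp beside $F$. Form $\Sigma_2$ in the same way with $D$ and $D'$ exchanged.

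Counting points on fibres shows that the coordinate vectors satisfy $\Sigma_1+\Sigma_2=2\Sigma$. Since $\Sigma$ lies on an extreme ray, $\Sigma_1$ is a multiple of $\Sigma$. Both are spheres, so their coordinates are equal. Matching their discs in order gives an isotopy from one to the other along the fibres of $N$. Hence $\Sigma$ and $\Sigma_1$ separate the points outside $N$ in the same way.

If $A_0$ contained a block, then $\Sigma$ would separate its centre from the centre of a block in $B$, and $\Sigma_1$ would not. So $A_0$ contains no block. Blocks are disjoint from $F$, and therefore every disc of $\Sigma$ meeting $D$ bounds a prism in $A$. Thus $D\subset V$, and $V$ is simply connected.
\end{proof}

\begin{lem}\label{lem:discs}
If $a+b\ge1$, then every component of $\Omega(a,b)$ is an open disc.
\end{lem}

\begin{proof}
Let $\gamma$ be a simple closed curve in $\Omega(a,b)$. By Lemma~\ref{lem:fins}, a simple closed curve in $U_A$ bounds a disc of area less than $W/2$, and this smaller side lies in $U_A$. Its image under $\sigma_A$ is the smaller side of the image curve. The same holds for $B$. Applying this successively to the curves $\gamma+i$ shows that the smaller side of $\gamma$ lies in $\Omega(a,b)$.
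\end{proof}

\subsection{Spirals are short}

A \emph{Brouwer homeomorphism} is an orientation preserving homeomorphism $h$ of the plane without fixed points. We use Brouwer's lemma: \emph{if $D$ is an open disc with $D\cap h(D)=\emptyset$, then $D\cap h^k(D)=\emptyset$ for all $k\ne0$.} See \cite[Proposition 1.3]{franks}. Passing to a thin neighbourhood, the same holds for a finite tree in place of $D$.

\begin{lem}\label{lem:brouwer}
Let $C$ be a connected subcomplex of $\Sigma'$ and let $k\ge1$. Suppose that $C\cup s^kC$ is connected and lies in $\Omega_{2k}$. Then $C\cup s^kC$ can be embedded in the plane in such a way that $s^k|_C$ extends to a Brouwer homeomorphism.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:discs}, $C\cup s^kC$ lies in a closed disc $D\subset\Omega_{2k}$. Extend $s^k|_D$ to an orientation preserving homeomorphism $f$ of $\Sigma$. It has a fixed point, but none in $D$. Let $U$ be the component of $\Sigma\setminus\operatorname{Fix}(f)$ containing $D$. Then $f(U)=U$, since $f(D)$ meets $D$. The universal cover of $U$ is a plane. Lift $D$ to it, and take the lift of $f$ that maps the lifted $C$ into the lifted $D$. This lift has no fixed point.
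\end{proof}

\begin{pro}\label{pro:spiral}
Let $t\ge1$ and let $V_0$ be a component of $\Omega_t$. If $V_0\cap s^\delta V_0\ne\emptyset$ for some $\delta>0$, then $t\le Cn^2\delta$, where $C$ is a universal constant.
\end{pro}

\begin{proof}
Take $\delta$ minimal and put $\tau=s^\delta$. We may assume that $t\ge100\delta$. Let $V$ be the component of $\Omega_{20\delta}$ containing $V_0$; it is an open disc. Let $V'$ be the full subcomplex of $\Sigma'$ spanned by the vertices in $V$. It is a deformation retract of $V$. An \emph{exit} is an edge of $\Sigma'$ with exactly one end in $V$. We show that $V$ has $O(n^2)$ exits, and then that it has at least $t/\delta-O(1)$.

Choose a shortest edge path $\gamma=(a_0,\dots,a_p)$ in $V_0$ subject to $a_p=\tau a_0$. Let $\gamma^\circ=(a_0,\dots,a_{p-1})$. Then $\gamma^\circ\cap\tau\gamma^\circ=\emptyset$, since otherwise a proper subpath of $\gamma$ would join a vertex to its image.

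\medskip
\noindent\emph{Step 1: $V$ has $O(n^2)$ exits.}
We claim that $V\cap s^{\delta'}V=\emptyset$ whenever $0<\delta'<\delta$. Suppose not, and let $g=\gcd(\delta,\delta')$. As in the theorem of Fine and Wilf \cite{fw}, the multiples of $g$ in $[0,\delta+\delta')$ are joined to one another, within this interval, by the steps $+\delta$ and $-\delta'$. So the union $C_1$ of the complexes $s^iV'$ over these multiples is connected, and it meets $s^gC_1$. Moreover $C_1\cup s^gC_1\subset\Omega_{2\delta}$. By Lemma~\ref{lem:brouwer}, $s^g|_{C_1}$ extends to a Brouwer homeomorphism. A spanning tree of $\gamma$ containing $a_0$ and $a_p$ lies in $V_0$, so it is disjoint from its image under $s^g$ by the minimality of $\delta$. But it meets its image under $(s^g)^{\delta/g}=\tau$. This contradicts Brouwer's lemma and proves the claim.

Consequently $V$ contains a bounded number of terms of any window of length $40\delta+1$. The midpoint of an exit lies in $V$, and one end lies outside $\Omega_{20\delta}$. Lemma~\ref{lem:shallow} now gives the bound.

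\medskip
\noindent\emph{Step 2: A periodic line.}
Apply Lemma~\ref{lem:brouwer} to $\tau$ and the complex $\tau^{-1}V'\cup V'\cup\tau V'$, and let $h$ be the resulting Brouwer homeomorphism. Call a tree $S\subset V'$ \emph{free} if $S\cap\tau S=\emptyset$. The sets $h^kS$, for $k\in\mathbb Z$, are then pairwise disjoint. In particular this applies to $\gamma^\circ$.

Extend $\gamma$ in both directions by the rule $a_{i+p}=\tau a_i$, and likewise for its edges, until it first leaves $V$. This gives a properly embedded line $\alpha$ in $V$. Write $\gamma_j=\tau^j\gamma^\circ$, and let $J$ be the set of integers $j$ with
\[
2(|j|+2)\delta\le t-20\delta .
\]
For $j\in J$, the paths $\gamma_{j-1},\gamma_j,\gamma_{j+1}$ lie on $\alpha$. We have $|J|\ge t/\delta-O(1)$. Let $E$ be the component of $V\setminus\alpha$ to the left of $\alpha$. We say that an edge or a triangle lies in $E$ if its interior does.

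A \emph{tree at $j$} is a free tree obtained from $\gamma_j$ by successively attaching edges in $E$, each leading to a new vertex. Such a tree meets $\alpha$ only in $\gamma_j$, because every other vertex of $\alpha$ lies in one of its iterates under $h$. It is \emph{complete} if one of its vertices is an end of an exit lying in $E$.

\medskip
\noindent\emph{Step 3: An incomplete tree $S$ at $j\in J$ can be enlarged.}
It suffices to find an edge in $E$ from $S$ to a vertex outside $\tau^{-1}S\cup S\cup\tau S$. That vertex lies in $V$, as $S$ is incomplete, and attaching the edge keeps the tree free.

Suppose there is no such edge. Call an edge \emph{mixed} if exactly one of its ends is in $S$. Each triangle has zero or two mixed edges. There are exactly two mixed edges on $\alpha$. One leads to $\gamma_{j-1}\subset\tau^{-1}S$, and the other to $\gamma_{j+1}\subset\tau S$. Start at the first, and follow the strip of triangles in $E$ that cross mixed edges. A mixed edge in $E$ has triangles of $E$ on both sides, so the strip ends at the second mixed edge on $\alpha$.

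The outer ends of the mixed edges in this strip lie in $\tau^{-1}S\cup\tau S$, and consecutive ones are equal or adjacent. Since $\tau^{-1}S$ and $\tau S$ are disjoint, some edge $e$ of $V'$ joins $\tau^{-1}S$ to a vertex $y\in\tau S$. Consider the tree $R=\tau^{-1}S\cup e$. Its vertices lie in $h^{-1}S\cup hS$, while those of $hR$ lie in $S\cup h^2S$. So $R\cap hR=\emptyset$. But $y\in R\cap h^2R$, which contradicts Brouwer's lemma.

\medskip
\noindent\emph{Step 4: $V$ has at least $|J|$ exits.}
We construct complete trees $S_j$ at all $j\in J$ such that $S_j\cap S_{j+1}=\emptyset$. The first is obtained by repeating Step~3. Given $S_j$, start with $\gamma_{j+1}$ and attach the images under $\tau$ of the edges that were attached to $\gamma_j$, in the same order. Stop as soon as the tree is complete. Until then, each new edge lies in $E$, because $\tau$ preserves the left side of $\alpha$. It is not an exit, so its new end lies in $V$, and the tree remains free. If the edges run out before the tree is complete, continue with Step~3. Call the result $S_{j+1}$. Either $S_{j+1}\subset\tau S_j$ or $S_j\subset\tau^{-1}S_{j+1}$. In both cases $S_j\cap S_{j+1}=\emptyset$, since both trees are free.

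Let $\lambda_j$ be a ray that leaves $\alpha$ along $S_j$ and ends with an exit in $E$. Each $\lambda_j$ separates the half-plane $E\cup\alpha$. Consecutive rays are disjoint, and their initial points occur in order along $\alpha$. Hence all the rays are disjoint, and they end with distinct exits. Together with Step~1, this gives $t/\delta=O(n^2)$.
\end{proof}

\begin{cor}\label{cor:count}
For $t\ge1$, each component $V$ of $\Omega(t-1,t)$ or $\Omega(t,t-1)$ contains the barycentres of only $O(n^4)$ simplices of $\Sigma'$ that have a vertex outside $\Omega_{2t}$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:shallow}, these barycentres lie in $O(n^2)$ windows of length at most $4t+1$. This suffices if $t=1$. If $t\ge2$, then $V$ lies in a component of $\Omega_{t-1}$. By Proposition~\ref{pro:spiral}, it contains $O(n^2)$ terms of each parity from each window.
\end{proof}

\section{The box construction}\label{sec:boxes}

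\subsection{Plates and boxes}

Fix $t\ge1$. The set $\Omega(t-1,t)$ is invariant under $\sigma_A$. A \emph{$t$--plate} in $A$ is either the union of the open fibres in $A$ over a component of $\Omega(t-1,t)$, or an open prism in $A$ that does not lie over this set. Define $t$--plates in $B$ using $\Omega(t,t-1)$. By Lemmas~\ref{lem:fins} and~\ref{lem:discs}, a plate is the product of an open disc with an open interval. Its two ends are open discs in $\Sigma$, termed \emph{$t$--floors} of the corresponding side. A floor is \emph{shared} if it is a floor of both sides.

Each $2t$--plate lies in a unique $t$--plate. By Corollary~\ref{cor:count}, each $t$--floor is the interior of a polygon with $O(n^4)$ sides, and contains $O(n^4)$ of the $2t$--floors of the same side.

\begin{lem}\label{lem:unshared}
Only $O(n^2)$ of the $t$--floors are not shared.
\end{lem}

\begin{proof}
Let $Y$ be the set of cells that are critical or lie in exactly one of $\Omega(t-1,t)$ and $\Omega(t,t-1)$. A cell of the second kind is carried to a critical cell by the shift through $t-1$ or $1-t$. So $Y$ has $O(n)$ cells, and each lies in the closure of $O(n)$ floors. By the definition of plates, a floor whose closure contains no cell of $Y$ is shared.
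\end{proof}

Let $\HH$ be a set of shared $t$--floors. Glue the $t$--plates together along all shared floors that are not in $\HH$. The plates form chains, and no chain closes up, because $s$ has no periodic points. Each chain is therefore the interior of a product of a polygon with an interval, which we call a \emph{box}. Let $K_t(\HH)$ be the complement in $M$ of the open boxes and the open blocks. This is a partition. Write $K_t=K_t(\emptyset)$.

\begin{lem}\label{lem:size}
The partition $K_t(\HH)$ has a triangulation of size $\poly(n+|\HH|)$ in which the ends and sides of all boxes, and the faces of all blocks, are subcomplexes.
\end{lem}

\begin{proof}
There are $O(n^2)+|\HH|$ boxes, and each has $O(n^4)$ sides. A side is a rectangle between two parallel normal arcs in a face of $T$. Mark the edges of $\Sigma$ that are critical or lie in the frontier of an end of a box. The polynomially many marked arcs cut the faces of $T$ into discs, and cut $\Sigma$ into planar surfaces. The partition is a union of some of these pieces. No side passes through the interior of an end of a box, since it would then enter that box. So pieces of the two kinds meet only along marked arcs and their endpoints. Triangulate each piece with a number of triangles linear in its boundary length.
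\end{proof}

\begin{lem}\label{lem:halve}
For every $t\ge1$, we have $d(K_{2t},K_t)\le\poly(n)$.
\end{lem}

\begin{proof}
Let $\HH$ be the set of shared $t$--floors that contain an unshared $2t$--floor. Let $\HH'$ be the set of shared $2t$--floors that lie in a member of $\HH$ or in an unshared $t$--floor. Then $|\HH|=O(n^2)$ and $|\HH'|=O(n^6)$. The partition $K_t(\HH)$ is obtained from $K_t$ by cutting boxes along $|\HH|$ horizontal discs. By Lemmas~\ref{lem:partition} and~\ref{lem:size}, this costs $\poly(n)$ moves. The same holds for $K_{2t}(\HH')$ and $K_{2t}$.

Now consider a box $D\times I$ of $K_t(\HH)$. Every $2t$--floor inside one of its interior floors is shared and is not in $\HH'$. So all plates of this box are subdivided into $2t$--plates by the same pattern, and these are glued together throughout the box. At the two ends of the box, every $2t$--floor is unshared or belongs to $\HH'$. Hence $K_{2t}(\HH')$ is obtained from $K_t(\HH)$ by adding walls $G\times I$ in each box, where $G$ cuts $D$ into discs. By Lemmas~\ref{lem:spine} and~\ref{lem:size}, removing these walls costs $\poly(n)$ moves.
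\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boxes}]
Let $t$ be the least power of two exceeding $W$. Then the $t$--plates are single prisms, and $K_t$ is the union of $T^{(2)}$ with the first and last disc of each type in $\Sigma$. So $d(T,K_t)\le\poly(n)$. By Lemma~\ref{lem:exists}, $O(n)$ applications of Lemma~\ref{lem:halve} lead from $K_t$ to $K_1$.

The $1$--floors are the components of $U_A$ and $U_B$. Each has a critical edge in its frontier, so there are $O(n)$ of them. Adding the shared ones to $K_1$ gives a partition $K^\Sigma$, which is the union of $\Sigma$ and the boundaries of the blocks. It has size $\poly(n)$, and $d(T,K^\Sigma)\le\poly(n)$.
\end{proof}

\subsection{Crushing by local moves}

We say that a triangulation, partition or spine is \emph{reduced at cost $q$} to a list $X_1,\dots,X_k$ if the list is obtained from it by at most $q$ operations of the following two kinds: a Pachner move on one member, or cutting a partition of size at most $q$ along a sphere. If $X$ describes $S^3$, then Lemmas~\ref{lem:kappa} and~\ref{lem:cut} give
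\begin{equation}\label{eq:reduce}
\kappa(X)\le\sum_j\kappa(X_j)+\poly(q).
\end{equation}
It is important that each $\kappa(X_j)$ appears with coefficient one.

Call a partition \emph{elementary} if it is a sphere, or consists of discs attached to a circle along which three sheets meet. In our setting, such a partition describes $S^3$ or $L(3,1)$, and there are only finitely many types. The next lemma is Matveev's simplification of spines \cite[Chapter 2]{mat}, with its cost recorded.

\begin{lem}\label{lem:matveev}
Let $P$ be a spine of size $m$. Suppose that the link of every point of $P$ embeds in the complete graph on four vertices, and that exactly $v$ links are homeomorphic to this graph. Then $P$ can be reduced at cost $\poly(m)$ to elementary partitions together with triangulations having at most $v$ tetrahedra in total.
\end{lem}

\begin{proof}
Triangulate $P$ and collapse it as far as possible. Apart from isolated points, each link is now empty, a circle, a theta graph or the complete graph. So the spine is the union of a graph and of disjoint \emph{simple} polyhedra, meaning polyhedra with only these three kinds of link. At most $v$ points have the complete graph as link; these are the \emph{true vertices}.

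For each edge of the graph, the co-core of its 1--handle and a disc in the adjacent complementary ball form a sphere. Add these discs to the handle partition and cut along the sphere. On each side, merge the cap with the adjacent ball and then with the remaining half of the handle. The effect is to delete the edge from the spine. After doing this for every edge, each spine is a point or a simple polyhedron. The handle partition of a point is a sphere.

Next let $\gamma$ be a curve in a region of a simple spine, parallel to a boundary component of that region. Its two copies on the boundaries of the complementary balls bound disjoint properly embedded discs. Add these discs, cut along the sphere that they form, and on each side remove one of the two discs by a merge. The effect is to cut the spine along $\gamma$ and cap both ends with discs. Do this for all boundary components of all regions. The total size remains $O(m)$, and no true vertex is created.

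Since regions are planar, each resulting spine is a sphere, or has only discs as regions. In the latter case its singular graph is connected. If it has no true vertex, then it is elementary. Otherwise it is dual to a triangulation with one tetrahedron for each true vertex, and Lemma~\ref{lem:spine}(b) applies.
\end{proof}

\begin{pro}\label{pro:crush}
A triangulation with $n$ tetrahedra that contains a vertex sphere can be reduced at cost $\poly(n)$ to elementary partitions together with triangulations having at most $n-1$ tetrahedra in total.
\end{pro}

\begin{proof}
Pass to $K^\Sigma$ and cut along $\Sigma$. Consider the side $A$. By Lemma~\ref{lem:fins}, the partition $K^\Sigma_A$ is the 2--skeleton of a cell decomposition whose 3--cells are the blocks in $A$, the 1--plates in $A$ and the cap. Each side of a 1--plate is a face of a block, so this decomposition has size $O(n)$.

We modify it if $\Sigma$ contains octagons. A block next to an octagon has a unique edge that does not lie in $\Sigma$ but has both ends on the octagon. Bisect the block by a disc bounded by this edge and an arc in the octagon.

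By Lemma~\ref{lem:spine}(b), we may pass to the dual 2--skeleton. We now remove the cells dual to the cap and to the cells of $\Sigma$. Puncture the 2--cells dual to a maximal tree in the 1--skeleton of $\Sigma$. The other edges of $\Sigma$ are dual to a tree in $\Sigma$, and we collapse the corresponding 2--cells, starting from its leaves. Finally collapse the last edge at the centre of the cap. Call the resulting spine $P_A$.

Each face not in $\Sigma$ has at most three edges not in $\Sigma$. So, away from the centres of 3--cells, the links in $P_A$ are suspensions of at most three points. At the centre of a 3--cell, the link has a vertex for each face not in $\Sigma$ and an edge for each edge not in $\Sigma$. It is
\begin{itemize}
\item a circle, for a plate or for a block at a vertex of $T$;
\item a theta graph, for a block next to a quadrilateral;
\item a circle with a tail, for each half of a block next to an octagon;
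\item the complete graph on four vertices, for the central block of a tetrahedron containing no quadrilateral or octagon.
\end{itemize}
The same holds for $P_B$. As $\Sigma$ contains a quadrilateral or an octagon, the last case occurs at most $n-1$ times in $P_A$ and $P_B$ together. Apply Lemma~\ref{lem:matveev}.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:main} and~\ref{thm:efficient}]
Let $T$ be a triangulation of $S^3$ with $n$ tetrahedra. It contains a vertex sphere by Lemma~\ref{lem:exists}. For the finitely many elementary partitions of $S^3$, the value of $\kappa$ is bounded, by Pachner's theorem and Lemma~\ref{lem:kappa}. So Proposition~\ref{pro:crush} and \eqref{eq:reduce} give an increasing polynomial $q$ with
\[
\kappa(T)\le\sum_j\kappa(T_j)+q(n),
\]
where the $T_j$ are triangulations of $S^3$ with at most $n-1$ tetrahedra in total. By induction, $\kappa(T)\le n\,q(n)$. The last inequality of Lemma~\ref{lem:kappa} now proves Theorem~\ref{thm:main}.

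Next let $M$ be as in Theorem~\ref{thm:efficient}, and suppose that $T$ is not 0--efficient. Apply Lemma~\ref{lem:exists} and Proposition~\ref{pro:crush}. Each cut of $M$ splits off a partition of $S^3$ of size $\poly(n)$, and for such a partition we now know that $\kappa\le\poly(n)$. By the second part of Lemma~\ref{lem:cut}, $T$ is within $\poly(n)$ moves of the member of the final list that describes $M$. This member is not elementary, so it is a triangulation with fewer than $n$ tetrahedra. After fewer than $n$ repetitions we reach a 0--efficient triangulation.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simplicial}]
Starring a simplex is a special case of splitting a vertex. So a simplicial triangulation is related to its second barycentric subdivision by polynomially many moves through simplicial complexes. By Theorem~\ref{thm:main}, it remains to show that if $T_1$ and $T_2$ differ by one move, then the same is true of their second barycentric subdivisions.

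To \emph{bisect} a $k$--cell is to cut it in two by a new $(k-1)$--cell with boundary in the existing skeleton. A Pachner move is a bounded sequence of bisections and their inverses. For the 2--3 move, remove the common face, bisect the bipyramid by a quadrilateral through its two apexes, bisect this by the new edge, and add the third new triangle. For the 1--4 move, bisect the tetrahedron by a triangle parallel to one face, star this triangle by three bisections, and add the remaining faces as for the 2--3 move.

Now pass to the associated handle decompositions. These are cell complexes in which every closed cell is embedded, and their barycentric subdivisions are the second barycentric subdivisions of the original complexes. A bisection cuts one handle by two parallel discs. This is achieved by polynomially many bisections of edges, faces and 3--cells, through complexes with embedded cells.

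Finally, suppose that a cell $\sigma$ of such a complex is bisected, so that $\partial\sigma=D_+\cup D_-$. The link of its barycentre is a join $\partial\sigma*L$. The barycentric subdivision changes by splitting this vertex along $D_+*L$ and then along $D_-*L$. Vertex splits are realised through simplicial complexes, which completes the proof.
\end{proof}

\section{Two specimens}\label{sec:examples}

\subsection{The doubled tetrahedron}

Glue two tetrahedra by the identity on their boundaries. This is the triangulation of $S^3$ noted in \cite{st} to carry a curve of solutions to the gluing equations. A quadrilateral in one tetrahedron and its mirror image in the other form a vertex sphere. There are no prisms, so the box construction has nothing to do. Each side consists of two blocks whose dual links are theta graphs, and $P_A$ and $P_B$ each consist of three discs attached to a circle. Proposition~\ref{pro:crush} thus finishes in one step. By Theorem~\ref{thm:main}, every triangulation of $S^3$ is polynomially close to this one, however its edges are knotted.

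\subsection{Hidden balls}

Let $T$ be a triangulation of $M$ with $n$ tetrahedra that contains a 3--ball as a subcomplex. Cutting along the boundary of the ball splits off a 3--sphere. By Lemma~\ref{lem:cut} and the bound on $\kappa$ obtained above, $T$ is within $\poly(n)$ moves of the triangulation in which the ball is replaced by the cone on its boundary. So complexity hidden in a ball never accounts for more than polynomially many moves.

We have made no attempt to optimise the degrees of the polynomials. We also do not prove a polynomial bound between arbitrary triangulations of a manifold other than $S^3$. For the manifolds of Theorem~\ref{thm:efficient}, that problem is now reduced to the case of 0--efficient triangulations.

\end{document}
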